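\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Mod}[1]{\ (\textup{mod}\ #1)}
\providecommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[]{Lattice points in three-dimensional rational ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of a new estimate for exponential sums at Farey points, we show that the lattice point remainder of a three-dimensional rational ellipsoid dilated by $R$ is $O(R^{1.2994})$. With the recently obtained zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions, the bound becomes $O(R^{1.2922})$. Both estimates are new even for the sphere, and both carry over to Gauss's mean value formula for class numbers.
\end{abstract}

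\maketitle

\tableofcontents

\section{Introduction}
This paper is devoted to upper bounds for the remainder
\begin{equation*}
\mathcal{R}_F(R)=\#\{\mathbf{x}\in\Z^3: F(\mathbf{x})\le R^2\}-\frac{4\pi R^3}{3\sqrt{\det A}},
\end{equation*}
where $F(\mathbf{x})=\mathbf{x}^{t}A\mathbf{x}$ is a positive definite ternary quadratic form with rational coefficients. The case $F=x_1^2+x_2^2+x_3^2$ is the Gauss sphere problem.

We obtain two exponents. The first relies only on the refereed literature. The second also uses the statement
\begin{equation}\label{eq:Z}
L(s,\chi)\neq 0\quad\text{for }\Re s>7/8\text{ and every quadratic Dirichlet character }\chi,
\end{equation}
which is a special case of Theorem 1.1 of the recent preprint \cite{OAI}. Our main result is the following.

\begin{thm}\label{thm:main}
For every positive definite rational ternary form $F$ and every $\epsilon>0$,
\begin{equation*}
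\mathcal{R}_F(R)\ll_{F,\epsilon}R^{1+\theta+\epsilon}\quad (R\geq 1),
\end{equation*}
where
\begin{equation}\label{eq:theta1}
\theta=\frac{935}{3123}=0.29939\ldots.
\end{equation}
Given \eqref{eq:Z}, one can take
\begin{equation}\label{eq:theta2}
\theta=\frac{71}{243}=0.29218\ldots.
\end{equation}
\end{thm}

For the sphere, Chen \cite{Ch} and Vinogradov \cite{V} obtained the exponent $4/3$ in place of $1+\theta$. Chamizo and Iwaniec \cite{CI1} reached $29/22$ by combining exponential sums with short averages of class numbers. Heath-Brown \cite{HB2} estimated these averages with his quadratic large sieve and obtained $21/16=1.3125$. Recently Bellotti and Kerr \cite{BK} lowered this to $55/42=1.3095\ldots$. For general rational ellipsoids, the exponent $21/16$ is due to Chamizo, Crist\'obal and Ubis \cite{CCU}. The conjectured exponent is $1$, and this conjecture remains open.

We deduce Theorem \ref{thm:main} from a result on the Hurwitz class numbers $H(n)$. In the next two theorems $\theta$ is given by \eqref{eq:theta1}, or by \eqref{eq:theta2} if \eqref{eq:Z} is used.

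\begin{thm}\label{thm:hurwitz}
Let $a,D,M$ be positive integers such that $8\mid M$, $(a,M)=1$ and every prime factor of $D$ divides $M$. There are constants $c_1,c_2$, depending on $a,D,M$, such that
\begin{equation}\label{eq:hurwitz}
\sum_{\substack{n\le X\\ n\equiv a\Mod{M}}}H(4Dn)=c_1X^{3/2}+c_2X+O\left(X^{(1+\theta)/2+\epsilon}\right).
\end{equation}
\end{thm}

Another consequence concerns the number $h(-n)$ of classes of primitive positive definite binary forms of discriminant $-n$.

\begin{thm}\label{thm:gauss}
We have
\begin{equation*}
\sum_{n\le X}h(-n)=\frac{\pi}{18\zeta(3)}X^{3/2}-\frac{3}{2\pi^2}X+O\left(X^{(1+\theta)/2+\epsilon}\right).
\end{equation*}
\end{thm}

Chamizo and Iwaniec \cite{CI2} proved this formula with the exponent $29/44$. For recent work on it, see Jia, Luo, Song and Xiong \cite{JLSX}.

The proof of Theorem \ref{thm:hurwitz} has three parts.

First, $H(4n)$ is a special value of Zagier's $L$-series \cite{Z}, which is built from the numbers of roots of quadratic congruences. We expand these numbers in additive characters and dualize the sum over $n$. For the discriminants $n^2-4$ and $n^2-4l^2$ this technique is used in \cite{SY} and \cite[Section~4]{BF}, where it produces Kloosterman sums. Here it produces Gauss sums, and the remainder splits into pieces $S(K,Q)$ with moduli of size $Q$ and frequencies of size $1/K$.

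Second, we estimate $S(K,Q)$ for small $K$ or large $Q$ by character sums, in the spirit of \cite{CI1,HB2}. The inputs are the Weyl bound, the quadratic large sieve and \eqref{eq:Z}. We claim no novelty for their use; compare \cite{BK,JLSX}.

Finally, quadratic reciprocity bounds $S(K,Q)$ by the mean value of an exponential sum over Farey fractions. The standard steps, which are differencing, stationary phase and the Cauchy--Schwarz inequality, leave a diagonal term $(R/K)^{1/2}$. The same term limits the exponential sum estimate of \cite{CI1}. The new point is to use positivity to replace the fractions with denominator $h$ by all fractions with denominator $uh$, and then to average over $u\asymp U$. This factorizes the dual variable and divides the diagonal term by $U^{1/4}$; see Lemma \ref{lem:farey}. In other settings, enlarging a family by an auxiliary factor goes back at least to Iwaniec \cite{I} and Heath-Brown \cite{HB1}.

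\section{Notation}
Throughout, $X=R^2$ is large, $\epsilon>0$ is small and $e(x)=\exp(2\pi ix)$. Implied constants may depend on $\epsilon,a,D,M$ and $F$. We write $f\lesssim g$ if $f\ll R^{C\epsilon}g$ for an absolute constant $C$. A quantity is negligible if it is $O(R^{-B})$ for every $B$. The number of divisors of $m$ is $\tau(m)$, and $v\mid M^\infty$ means that all prime factors of $v$ divide $M$. The Fourier transform is
\begin{equation*}
\widehat f(\xi)=\int_{-\infty}^{\infty}f(x)e(-x\xi)\,dx.
\end{equation*}

Let $\chi$ be a primitive quadratic character of conductor $q>1$. The Weyl bound \cite{CoI,PY} states that
\begin{equation}\label{eq:weyl}
L(1/2+it,\chi)\ll (q(1+|t|))^{1/6+\epsilon}.
\end{equation}
By Littlewood's classical argument (the Borel--Carath\'eodory and three circles theorems), \eqref{eq:Z} implies
\begin{equation}\label{eq:lind}
L(7/8+\epsilon+it,\chi)\ll (q(1+|t|))^{\epsilon}.
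\end{equation}
The quadratic large sieve \cite[Corollary~2]{HB1} gives
\begin{equation}\label{eq:ls}
\sum_{\chi}\Bigl|\sum_{m\le Y}a_m\chi(m)\Bigr|^2\ll (VY)^{\epsilon}(V+Y)Y\max_m|a_m|^2,
\end{equation}
where $\chi$ runs over the primitive quadratic characters of conductor at most $V$.

We need two results from \cite[Chapters~2 and 3]{GK}. The first is the second derivative test: if $|f''|\asymp\Lambda$ on an interval $\mathcal I$ of length $\ell$, then
\begin{equation}\label{eq:second}
\sum_{m\in\mathcal I}e(f(m))\ll \ell\Lambda^{1/2}+\Lambda^{-1/2}+1.
\end{equation}
For the second, let $(\kappa,\lambda)$ be one of the exponent pairs
\begin{equation*}
B(0,1)=(1/2,1/2),\qquad BA^3B(0,1)=(11/30,8/15).
\end{equation*}
There are $r_0$ and $\epsilon_0>0$ with the following property. Suppose that, on an interval $\mathcal I$ of numbers $m\asymp Y$, the first $r_0$ derivatives of $f(m)$ agree with those of $\Theta(m/Y)^{2/3}$ up to a relative error $\epsilon_0$, where $\Theta\ne0$ is real. Then
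\begin{equation}\label{eq:pair}
\sum_{m\in\mathcal I}e(f(m))\ll (|\Theta|/Y)^{\kappa}Y^{\lambda}+Y/|\Theta|.
\end{equation}

Lastly, by \cite[Lemma~1]{FI}, the number of integers $u_1,u_2\in[U,2U)$ and $j_1,j_2\in[J,2J)$ with $|j_1/j_2-(u_2/u_1)^2|\le\eta$ is
\begin{equation}\label{eq:spacing}
\ll UJ\log(2UJ)+\eta U^2J^2.
\end{equation}

\section{Roots of quadratic congruences}
For $n\in\Z$ define
\begin{equation*}
\varrho_c(n)=\#\{x\Mod{c}:x^2+n\equiv0\Mod{c}\},\qquad B_c(n)=\sum_{d\mid c}\mu(c/d)\varrho_d(n).
\end{equation*}
Both are multiplicative in $c$, and $B_c(t^2n)=B_c(n)$ for $(t,c)=1$. By orthogonality,
\begin{equation}\label{eq:Bgauss}
B_c(n)=\frac1c\sum_{\substack{b\Mod{c}\\(b,c)=1}}G(b,c)e\Bigl(\frac{bn}{c}\Bigr),\qquad G(b,c)=\sum_{x\Mod{c}}e\Bigl(\frac{bx^2}{c}\Bigr).
\end{equation}
In particular $|B_c(n)|\le\sqrt{2c}$. For odd $c$ and $(b,c)=1$ we have
\begin{equation}\label{eq:gauss}
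G(b,c)=\varepsilon_c\Bigl(\frac bc\Bigr)\sqrt c,
\end{equation}
where $\varepsilon_c=1$ or $i$ according as $c\equiv1$ or $3\Mod{4}$.

For $n\ge1$, Zagier's series is $\mathscr L_{-4n}(s)=\zeta(2s)\sum_cB_c(n)c^{-s}$, and its value at $s=1$ is $\pi H(4n)/\sqrt{4n}$; see \cite{Z}. Thus
\begin{equation}\label{eq:classnumber}
H(4n)=\frac{\pi}{3}\sqrt n\prod_p\sigma_p(n),\qquad \sigma_p(n)=\sum_{k\ge0}\frac{B_{p^k}(n)}{p^{k}}.
\end{equation}
We also use the classical bound $H(n)\ll n^{1/2+\epsilon}$. Until Section \ref{sec:appl}, the integers $a,D,M$ are as in Theorem \ref{thm:hurwitz}.

\begin{lem}\label{lem:conv}
Let $n\geq1$ and let $\chi_n$ be the primitive character attached to $\Q(\sqrt{-Dn})$. Then
\begin{equation*}
\mathbf 1_{(q,M)=1}B_q(Dn)=\sum_{lm=q}g_n(l)\chi_n(m),\qquad \sum_{l\geq1}\frac{|g_n(l)|}{l^{1/2+\epsilon}}\ll n^{\epsilon}.
\end{equation*}
\end{lem}
\begin{proof}
Suppose that $p^v\,\|\,Dn$ and $k>v$. Then $\varrho_{p^k}(Dn)$ vanishes for odd $v$ and equals $p^{v/2}\varrho_{p^{k-v}}(Dn/p^v)$ for even $v$. By Hensel's lemma, $B_{p^k}(Dn)=0$ for $k\ge v+4$. If $p\nmid Mn$, then $B_p(Dn)=\chi_n(p)$ and $B_{p^k}(Dn)=0$ for $k\ge2$.

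Therefore the Euler factor of $\sum g_n(l)l^{-s}$ is $1-p^{-2s}$ for $p\nmid Mn$. At the other primes, $\sum_k|g_n(p^k)|p^{-k/2}\le 3(v+4)$. The product of these bounds is $O(n^\epsilon)$.
\end{proof}

\begin{lem}\label{lem:poisson}
For $(q,M)=1$ and any Schwartz function $f$,
\begin{equation*}
\sum_{n\equiv a\Mod{M}}B_q(Dn)f(n)=\frac{1}{M\sqrt q}\sum_{h\in\Z}\gamma_h(q)\widehat f\Bigl(\frac{h}{Mq}\Bigr),
\end{equation*}
where
\begin{equation*}
\gamma_h(q)=\varepsilon_q\Bigl(\frac{-DMh}{q}\Bigr)e\Bigl(\frac{ah\overline q}{M}\Bigr).
\end{equation*}
Put $\gamma_h(q)=0$ for $(q,M)>1$. Then, for $h\ne0$, the function $\gamma_h$ on the positive integers has period $M|h|$.
\end{lem}
\begin{proof}
Apply Poisson summation modulo $Mq$. By the Chinese remainder theorem, the coefficient of $\widehat f(h/Mq)$ is
\begin{equation*}
\frac1{Mq}e\Bigl(\frac{ah\overline q}{M}\Bigr)\sum_{n\Mod{q}}B_q(Dn)e\Bigl(\frac{h\overline Mn}{q}\Bigr).
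\end{equation*}
By \eqref{eq:Bgauss}, the last sum is $G(-h\overline{DM},q)$ if $(h,q)=1$ and zero otherwise. The formula now follows from \eqref{eq:gauss}. By quadratic reciprocity, $(\frac{-DM}{q})$ depends only on $q$ modulo $M$, and $(\frac hq)$ only on $q$ modulo $4|h|$. This gives the periodicity.
\end{proof}

\begin{lem}\label{lem:exact}
There is a smooth function $\Omega$ on $(0,\infty)$ such that, for all positive $n\equiv a\Mod{M}$,
\begin{equation}\label{eq:exact}
H(4Dn)=\sum_{(q,M)=1}B_q(Dn)\,\Omega(q/\sqrt n).
\end{equation}
For all $r,B\geq0$ it satisfies
\begin{equation}\label{eq:Omega}
u^r\Omega^{(r)}(u)\ll_{r,B}u^{-1}(1+u)^{-B}.
\end{equation}
Moreover, $\Omega(u)=C_1/u+C_0+O(u)$ for $u\le1$, with certain constants $C_0,C_1$.
\end{lem}
\begin{proof}
Let $f$ be a positive definite binary form of discriminant $-4n$. The function $\vartheta(t)=\sum_{\mathbf x\in\Z^2}\exp(-\pi tf(\mathbf x)/\sqrt n)$ satisfies $\vartheta(1/t)=t\vartheta(t)$. Hence $\vartheta(1)+2\vartheta'(1)=0$, that is,
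\begin{equation*}
1=\sum_{\mathbf x\ne0}\Phi(f(\mathbf x)/\sqrt n),\qquad \Phi(u)=(2\pi u-1)\exp(-\pi u).
\end{equation*}
Sum this over the $SL_2(\Z)$-classes of $f$ with the weights $2/|\Aut f|$. The total number of primitive representations of $c$, counted modulo automorphs, is $\varrho_c(n)$. So for every $n\ge1$,
\begin{equation*}
H(4n)=2\sum_{c,d\ge1}\varrho_c(n)\Phi(cd^2/\sqrt n)=\sum_{c\ge1}B_c(n)\Omega_0(c/\sqrt n),
\end{equation*}
where $\Omega_0(u)=2\sum_{d,l\ge1}\Phi(d^2lu)$. The Mellin transform of $\Omega_0$ is
\begin{equation*}
2(2s-1)\pi^{-s}\Gamma(s)\zeta(s)\zeta(2s).
\end{equation*}
Its only poles are simple ones at $s=1$ and $s=0$. Moving the contour in the inversion formula, we see that $\Omega_0$ has the analytic properties claimed for $\Omega$.

Now replace $n$ by $Dn$ with $n\equiv a\Mod{M}$. For $c\mid M^\infty$, the class of $n/a$ modulo $c$ is the square of a unit, so $B_c(Dn)=B_c(Da)$. By the proof of Lemma \ref{lem:conv}, only finitely many of these values are nonzero. Hence we may take
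\begin{equation*}
\Omega(u)=\sum_{c\mid M^\infty}B_c(Da)\,\Omega_0(cu/\sqrt D).\qedhere
\end{equation*}
\end{proof}

\section{Decomposition of the remainder}
Fix an even real Schwartz function $\varphi$ such that $\widehat\varphi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
\begin{equation*}
\Psi(t)=\int_t^\infty\varphi(x)\,dx,\qquad \psi(t)=\Psi(t)-\Psi(t/2).
\end{equation*}
Then $\psi$ is a Schwartz function and $2\pi i\xi\widehat\psi(\xi)=\widehat\varphi(2\xi)-\widehat\varphi(\xi)$. In particular, $\widehat\psi$ is supported on $1/2\le|\xi|\le2$. For a function $w$ supported on $[1/2,2]$ with $w^{(r)}\ll_r1$, define
\begin{equation}\label{eq:S}
S(K,Q)=\frac1Q\sum_{(q,M)=1}w\Bigl(\frac qQ\Bigr)\sum_{n\equiv a\Mod{M}}B_q(Dn)\,\psi\Bigl(\frac{n-X}{K}\Bigr).
\end{equation}
We always assume that
\begin{equation}\label{eq:range}
1\le K\le R^{1+2\epsilon},\qquad 1\le Q\le R^{1+\epsilon}.
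\end{equation}

\begin{lem}\label{lem:decomp}
Suppose that $S(K,Q)\lesssim R^\theta$ for all such $K$, $Q$ and $w$. Then \eqref{eq:hurwitz} holds.
\end{lem}
\begin{proof}
Consider
\begin{equation*}
\mathcal A_K=\sum_{\substack{n\geq1\\ n\equiv a\Mod{M}}}H(4Dn)\Psi\Bigl(\frac{n-X}{K}\Bigr).
\end{equation*}
The function $\Psi(t)-\mathbf 1_{t\le0}$ is rapidly decreasing and, away from $t=0$, odd. Thus $\mathcal A_1$ differs from the left-hand side of \eqref{eq:hurwitz} by $\lesssim R$. Let $K_0$ be the largest power of $2$ not exceeding $R^{1+2\epsilon}$. Then
\begin{equation*}
\mathcal A_1=\mathcal A_{K_0}+\sum_{1\le K=2^i<K_0}(\mathcal A_K-\mathcal A_{2K}).
\end{equation*}
We insert \eqref{eq:exact} in each term. By \eqref{eq:Omega}, the moduli $q\gg R^{1+\epsilon}$ are negligible.

First, consider $\mathcal A_{K_0}$. Let $f_q(t)=\Omega(q/\sqrt t)\Psi((t-X)/K_0)$ for $t>0$, and $f_q(t)=0$ for $t\le0$. This is a Schwartz function, and by \eqref{eq:Omega},
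\begin{equation*}
\int|f_q^{(r)}(t)|\,dt\ll_r q^{2-2r}+RK_0^{1-r}\qquad(r\geq2).
\end{equation*}
For $q>1$ we have $\gamma_0(q)=0$, so Lemma \ref{lem:poisson} bounds the contribution of $q$ by $O(q^{2-r}+RK_0(q/K_0)^r)$. For large $r$, the sum of these bounds over $q\le R^{1+\epsilon}$ is $O(1)$. The modulus $q=1$ contributes
\begin{multline*}
\frac1M\int_0^\infty(C_1\sqrt t+C_0)\Psi\Bigl(\frac{t-X}{K_0}\Bigr)dt+O(R)\\
=\frac{2C_1}{3M}X^{3/2}+\frac{C_0}{M}X+O\Bigl(R+\frac{K_0^2}{R}\Bigr),
\end{multline*}
where we used the oddness noted above.

Second, consider $\mathcal A_K-\mathcal A_{2K}$, which carries the weight $\psi((n-X)/K)$. We may restrict to $|n-X|\le KR^\epsilon$. In this range,
\begin{equation*}
\Omega(q/\sqrt n)-\Omega(q/R)\lesssim \frac{K}{qR}.
\end{equation*}
By Lemma \ref{lem:conv}, replacing $\Omega(q/\sqrt n)$ by $\Omega(q/R)$ therefore costs $\lesssim K^2/R\lesssim R$. Now extend the sum over $n$ to the whole progression and apply a smooth dyadic partition of unity in $q$. By \eqref{eq:Omega}, this gives $O(\log R)$ sums of the form $RS(K,Q)$. Since $\epsilon$ is arbitrary, the lemma follows.
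\end{proof}

\section{Some estimates for character sums}
In this section we use cancellation in the sum over $q$ in \eqref{eq:S}.

\begin{lem}\label{lem:char}
We have
\begin{align}
S(K,Q)&\lesssim KQ^{-1/2}R^{1/3},\label{eq:Sweyl}\\
S(K,Q)&\lesssim K^{1-1/(2r)}\bigl(1+R^{1/r}Q^{-1/2}\bigr)\qquad(r=3,4).\label{eq:Sls}
\end{align}
Given \eqref{eq:Z}, we also have
\begin{equation}\label{eq:Sz}
S(K,Q)\lesssim KQ^{-1/8}.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:conv}, up to a negligible error,
\begin{equation}\label{eq:Sconv}
|S(K,Q)|\ll\frac1Q\sum_{|n-X|\le KR^\epsilon}\ \sum_{l\le 2Q}|g_n(l)|\,\Bigl|\sum_m w\Bigl(\frac{lm}{Q}\Bigr)\chi_n(m)\Bigr|.
\end{equation}
The character $\chi_n$ is nonprincipal and has conductor $O(R^2)$. By Mellin inversion, the innermost sum is $\lesssim (Q/l)^{1/2}R^{1/3}$ if we use \eqref{eq:weyl}, and $\lesssim(Q/l)^{7/8}$ if we use \eqref{eq:lind}. This proves \eqref{eq:Sweyl} and \eqref{eq:Sz}.

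For \eqref{eq:Sls}, split the sum over $l$ into dyadic ranges $Y\le 2Q/l<2Y$ with $1\le Y\le 2Q$. In such a range $m\le2Y$ and $\sum_l|g_n(l)|\lesssim(Q/Y)^{1/2}$. Mellin inversion on the imaginary axis separates $l$ from $m$. Hence the range contributes to \eqref{eq:Sconv}
\begin{equation*}
\lesssim (QY)^{-1/2}\sup_{t}\sum_{|n-X|\le KR^\epsilon}\Bigl|\sum_{m\le2Y}\chi_n(m)m^{it}\Bigr|.
\end{equation*}
If $\chi_n=\chi_{n'}$ and $n\ne n'$, then $n$ and $n'$ have the same squarefree part, and so $|n-n'|\gg R$. By \eqref{eq:range}, each character occurs $\lesssim1$ times. We apply H\"older's inequality, and then \eqref{eq:ls} to the $r$-th power of the inner sum. The sum over $n$ is then
\begin{equation*}
\lesssim K^{1-1/(2r)}\bigl((R^2+Y^r)Y^r\bigr)^{1/(2r)},
\end{equation*}
and \eqref{eq:Sls} follows.
\end{proof}

\section{Exponential sums at Farey points}
\subsection{Reduction to Farey points}
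Put
\begin{equation*}
N=X/M^2,\qquad L=N/K^2,\qquad P=4M^2Q/K.
\end{equation*}
Let $v$ be a function supported on $[1/(2M^2),2/M^2]$ with $v^{(r)}\ll_rR^{r\epsilon}$. Define
\begin{equation*}
z(x)=v(x/K)e(N/x),\qquad Z(\xi)=\sum_{k\in\Z}z(k+\xi),
\end{equation*}
\begin{equation*}
\mathcal Z=P^{-3/2}K^{-1/2}\sum_{h\le P}\ \sum_{b\Mod{h}}|Z(b/h)|.
\end{equation*}

\begin{lem}\label{lem:reduce}
If $P<1$, then $S(K,Q)=0$. In general,
\begin{equation}\label{eq:Striv}
S(K,Q)\ll Q^{1/2},\qquad S(K,Q)\ll1+\sup_v\mathcal Z.
\end{equation}
If $K>R^{5/6}$, then $S(K,Q)\lesssim R^{1/4}$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:poisson} and the support of $\widehat\psi$,
\begin{equation*}
S(K,Q)=\frac{K}{MQ}\sum_{0<M|h|\le P}\sum_{q\geq1}\frac{w(q/Q)}{\sqrt q}\gamma_h(q)\,e\Bigl(-\frac{hX}{Mq}\Bigr)\widehat\psi\Bigl(\frac{hK}{Mq}\Bigr).
\end{equation*}
This gives the first assertion and the bound $Q^{1/2}$.

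Write $u^{-1/2}w(u)=\int w^*(t)u^{it}dt$, where $w^*$ is rapidly decreasing. The range $|t|>R^\epsilon$ is negligible. Put $x=q/(M|h|)$, so that the exponential equals $e(\mp N/x)$. By Lemma \ref{lem:poisson}, $\gamma_h(q)$ depends only on $x$ modulo $1$. Hence the sum over the class $q\equiv b\Mod{M|h|}$ has absolute value at most $Q^{-1/2}|Z(b/(M|h|))|$. Here $v(y)$, for $y>0$, is $y^{it}\widehat\psi(\pm1/(M^2y))$ or its complex conjugate. Since $KQ^{-3/2}\asymp P^{-3/2}K^{-1/2}$, we obtain \eqref{eq:Striv}.

Finally, \eqref{eq:second} and partial summation give $Z(\xi)\lesssim RK^{-1/2}$. Therefore $\mathcal Z\lesssim P^{1/2}R/K\lesssim(R/K)^{3/2}$, which proves the last assertion.
\end{proof}

\subsection{A perturbed monomial}
For small $\beta$, let $\Xi(\beta)$ be the value of
\begin{equation*}
t+\frac1{2(t^2-\beta)}
\end{equation*}
at its critical point near $t=1$. This critical point is nondegenerate, so $\Xi$ is analytic near $0$. We have $\Xi(0)=3/2$ and $\Xi'(0)=1/2$.

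\begin{lem}\label{lem:monomial}
Let $\beta>0$ be sufficiently small. Suppose that $\alpha_1,\alpha_2\asymp1$, $0\le\beta_1,\beta_2\le\beta$ and $\eta=|\alpha_1-\alpha_2|>0$. Put
\begin{equation*}
g(t)=\alpha_1t^{2/3}\,\Xi(\beta_1t^{2/3})-\alpha_2t^{2/3}\,\Xi(\beta_2t^{2/3}).
\end{equation*}
Then for $T,Y\gg1$ and any interval $\mathcal I$ of numbers $m\asymp Y$,
\begin{equation*}
\sum_{m\in\mathcal I}e(Tg(m/Y))\ll(T\eta/Y)^\kappa Y^\lambda+(T\beta)^{1/2}+Y(T\eta)^{-1/3}.
\end{equation*}
\end{lem}
\begin{proof}
We may assume that $T\eta\geq1$. Let $\delta=\eta+|\beta_1-\beta_2|$. For $t\asymp1$, the power series of $\Xi$ gives
\begin{equation}\label{eq:gexp}
g^{(r)}(t)=\frac{d^r}{dt^r}\Bigl(\frac32(\alpha_1-\alpha_2)t^{2/3}+\frac{\alpha_2}{2}(\beta_1-\beta_2)t^{4/3}\Bigr)+O_r(\beta\delta).
\end{equation}
If $\eta/\beta$ exceeds a large constant, then \eqref{eq:pair} applies with $|\Theta|=3T\eta/2$ and proves the lemma.

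Otherwise $\eta\le\delta\ll\beta$. The Wronskian of $(t^{2/3})''$ and $(t^{4/3})''$ does not vanish, so \eqref{eq:gexp} yields
\begin{equation*}
|g''(t)|+|g'''(t)|\asymp\delta,\qquad g^{(4)}(t)\ll\delta.
\end{equation*}
Thus the range of $t$ splits into $O(1)$ intervals, on each of which $|g''|\asymp\delta$ or $|g'''|\asymp\delta$. By \eqref{eq:second}, an interval of the first kind contributes $O((T\delta)^{1/2}+Y(T\delta)^{-1/2})$.

On an interval of the second kind, $g''$ is monotonic and the set where $|g''|\le\sigma\delta$ has length $O(\sigma)$. Let $\sigma_0=(T\delta)^{-1/3}$. The terms with $|g''|\le\sigma_0\delta$ contribute $O(1+\sigma_0Y)$. For dyadic $\sigma$ with $\sigma_0\le\sigma\ll1$, the terms with $\sigma\delta<|g''|\le2\sigma\delta$ contribute, by \eqref{eq:second},
\begin{equation*}
\ll\sigma(\sigma T\delta)^{1/2}+Y(\sigma T\delta)^{-1/2}+1.
\end{equation*}
The total is $O((T\delta)^{1/2}+Y(T\delta)^{-1/3})$, which is acceptable.
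\end{proof}

\subsection{The main estimate}
The parameters $J$, $U$ and $\Delta$ in the next lemma are free. The gain comes from the factor $U$ in the denominator of the second term.

\begin{lem}\label{lem:farey}
Let $R^{1/4}\le K\le R^{5/6}$ and $P\geq1$. Let $1\le J\le KR^{-\epsilon}$ and $1\le U\le R^2$ be integers, and let $0<\Delta\le1$. Then
\begin{multline}\label{eq:farey}
\mathcal Z^4\lesssim\Bigl(\frac{QU}{J}\Bigr)^2+\frac{L}{U\Delta}+\Delta^\kappa(LJ)^\lambda(UK)^{1+\kappa-\lambda}\\
+UL^{1/2}J^{3/2}+(LJ)^{2/3}\Delta^{-1/3}.
\end{multline}
\end{lem}
\begin{proof}
\emph{Step 1: differencing.} We have $JZ(\xi)=\sum_k\sum_{j=1}^Jz(k+2j+\xi)$, and only $O(K)$ values of $k$ contribute. By the Cauchy--Schwarz inequality, $|Z(\xi)|^2\ll KW(\xi)/J$, where
\begin{equation*}
W(\xi)=\frac1J\sum_{k\in\Z}\Bigl|\sum_{j=1}^Jz(k+2j+\xi)\Bigr|^2\geq0.
\end{equation*}
There are $O(P^2)$ pairs $(h,b)$ in $\mathcal Z$, and so
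\begin{equation}\label{eq:ZW}
\mathcal Z^2\ll\frac1{PJ}\sum_{h\le P}\ \sum_{b\Mod{h}}W(b/h).
\end{equation}
The function $W$ is smooth and has period $1$. For $y\in\Z$,
\begin{equation*}
c(y):=\int_0^1W(\xi)e(y\xi)\,d\xi=\sum_{|j|<J}\Bigl(1-\frac{|j|}{J}\Bigr)I(j,y),
\end{equation*}
where
\begin{equation*}
I(j,y)=\int v\Bigl(\frac{x-j}{K}\Bigr)\overline{v}\Bigl(\frac{x+j}{K}\Bigr)e\Bigl(\frac{2Nj}{x^2-j^2}+yx\Bigr)dx.
\end{equation*}

\emph{Step 2: enlarging the denominators.} Let $h\le P$ and $U\le u<2U$. Since $W\ge0$,
\begin{equation*}
\sum_{b\Mod{h}}W\Bigl(\frac bh\Bigr)\le\frac{2UP}{uh}\sum_{b\Mod{uh}}W\Bigl(\frac b{uh}\Bigr)=2UP\sum_{\nu\in\Z}c(uh\nu).
\end{equation*}
Average this over the $U$ values of $u$ and substitute it in \eqref{eq:ZW}. We have $c(-y)=\overline{c(y)}$. Collecting the terms with $h|\nu|=m$, we obtain
\begin{equation}\label{eq:inflated}
\mathcal Z^2\ll\frac{PU}{J}c(0)+\frac1J\sum_{m\ge1}\tau(m)\Bigl|\sum_{U\le u<2U}c(um)\Bigr|.
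\end{equation}

\emph{Step 3: stationary phase.} Let $y\geq0$ and $(j,y)\ne(0,0)$. Unless $j>0$ and $y\asymp jL/K$, repeated integration by parts gives
\begin{equation*}
I(j,y)\ll_BK\bigl(R^{-\epsilon}(|j|L+yK)\bigr)^{-B}.
\end{equation*}
Since $K,L\gg R^{1/4}$, these terms are negligible in total. In particular, $c(0)\ll K$.

Split the remaining terms into dyadic ranges $J_1\le j<2J_1$ with $1\le J_1\le J$, and put
\begin{equation*}
T=LJ_1,\qquad Y=\frac{T}{UK}.
\end{equation*}
Only $m\asymp Y$ contribute, so we may assume that $Y\gg1$. Let $x_0=(4Nj/y)^{1/3}\asymp K$. After the substitution $x=x_0t$, the phase of $I(j,y)$ is
\begin{equation*}
yx_0\Bigl(t+\frac{1}{2(t^2-j^2/x_0^2)}\Bigr).
\end{equation*}
Here $yx_0\asymp T\gg R^{1/3}$ and $j/x_0\ll R^{-\epsilon}$. The stationary phase lemma with parameters \cite[Lemma~3.1]{KPY} gives, up to a negligible error,
\begin{equation*}
I(j,y)=KT^{-1/2}V_j(y)\,e\bigl(yx_0\,\Xi(j^2/x_0^2)\bigr),\qquad |V_j(y)|+|yV_j'(y)|\lesssim1.
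\end{equation*}
For $y=um$ the phase equals $T\alpha(m/Y)^{2/3}\,\Xi(\beta(m/Y)^{2/3})$, where
\begin{equation*}
\alpha=\alpha(u,j)=\Bigl(\frac{4ju^2}{J_1U^2}\Bigr)^{1/3}\asymp1,\qquad
\beta=\beta(u,j)=\Bigl(\frac{j^2uJ_1}{4UK^3}\Bigr)^{2/3}\asymp\frac{J_1^2}{K^2}.
\end{equation*}
Denote this phase by $\phi_{u,j}(m)$, and absorb the factor $\max(0,1-j/J)$ into $V_j$. Since $PK\asymp Q$, inequality \eqref{eq:inflated} implies
\begin{equation}\label{eq:Sigma}
\mathcal Z^4\lesssim\Bigl(\frac{QU}{J}\Bigr)^2+\max_{J_1}\frac{K^2\Sigma^2}{J_1^2T},\qquad
\Sigma=\sum_{m\asymp Y}\Bigl|\sum_{u,j}V_j(um)e(\phi_{u,j}(m))\Bigr|.
\end{equation}

\emph{Step 4: the bilinear sum.} Divide the pairs $(u,j)$ into $O(1/\Delta)$ groups, in each of which $\alpha$ varies by at most $\Delta$. Apply the Cauchy--Schwarz inequality to the sum over $m$ and over the groups, and remove the weights by partial summation. With $\alpha_i=\alpha(u_i,j_i)$, this gives
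\begin{equation*}
\Sigma^2\lesssim\frac Y\Delta\sum_{\substack{u_1,j_1,u_2,j_2\\|\alpha_1-\alpha_2|\le\Delta}}\max_{\mathcal I}\Bigl|\sum_{m\in\mathcal I}e\bigl(\phi_{u_1,j_1}(m)-\phi_{u_2,j_2}(m)\bigr)\Bigr|.
\end{equation*}
By \eqref{eq:spacing}, there are $\lesssim UJ_1$ quadruples with $|\alpha_1-\alpha_2|\le1/(UJ_1)$. For these we bound the inner sum by $O(Y)$. For dyadic $\eta$ with $1/(UJ_1)\le\eta\le\Delta$, there are $\lesssim\eta U^2J_1^2$ quadruples with $\eta<|\alpha_1-\alpha_2|\le2\eta$. For these we use Lemma \ref{lem:monomial}. The resulting bound increases with $\eta$, and $T/Y=UK$. Hence
\begin{equation*}
\Sigma^2\lesssim\frac{UJ_1Y^2}{\Delta}+U^2J_1^2Y\Bigl((UK\Delta)^\kappa Y^\lambda+\frac{T^{1/2}J_1}{K}+\frac{Y}{(T\Delta)^{1/3}}\Bigr).
\end{equation*}
Using $UKY=T=LJ_1$, we find that
\begin{equation*}
\frac{K^2\Sigma^2}{J_1^2T}\lesssim\frac L{U\Delta}+\Delta^\kappa T^\lambda(UK)^{1+\kappa-\lambda}+UT^{1/2}J_1+T^{2/3}\Delta^{-1/3}.
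\end{equation*}
Since $J_1\le J$, the lemma follows from \eqref{eq:Sigma}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hurwitz}}
Put $E=R^\theta$, and note that both values of $\theta$ exceed $7/24$. By Lemma \ref{lem:decomp}, we must show that $S(K,Q)\lesssim E$. Write
\begin{equation*}
K=R^k,\qquad Q=R^{2k+d}.
\end{equation*}
By Lemma \ref{lem:reduce}, we may assume that $P\geq1$, $Q\ge E^2$ and $k\le5/6$. By \eqref{eq:Sweyl}, and by \eqref{eq:Sls} with $r=4$, we may also assume that
\begin{equation}\label{eq:kd}
d\le\frac23-2\theta,\qquad k\geq\frac{8\theta}7.
\end{equation}
It remains to choose the parameters in Lemma \ref{lem:farey} so that all five terms in \eqref{eq:farey} are $\lesssim E^4$.

First, let $L\le E^4$. Take
\begin{equation*}
(\kappa,\lambda)=(1/2,1/2),\quad U=1,\quad\Delta=L/E^4,\quad J=\lceil QE^{-2}R^{-3\epsilon}\rceil.
\end{equation*}
By \eqref{eq:range} we have $Q/K\ll R^\epsilon L^{1/2}\le R^\epsilon E^2$, and so $J\le KR^{-\epsilon}$. The first two terms are $\lesssim E^4$. By \eqref{eq:range} and \eqref{eq:kd}, the third and fourth terms are
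\begin{equation*}
\ll(KLQ^{1/2}+L^{1/2}Q^{3/2})E^{-3}\lesssim R^{2+d/2}E^{-3}\le R^{7/3}E^{-4}\le E^4.
\end{equation*}
The fifth term is $\ll(LQ^2)^{1/3}\lesssim(RE^2)^{2/3}\le E^4$.

Second, let $L>E^4$. Take
\begin{equation*}
(\kappa,\lambda)=(11/30,8/15),\quad U=\lceil L/E^4\rceil,\quad\Delta=1,\quad J=\lceil QU/E^2\rceil.
\end{equation*}
The first two terms are $O(E^4)$, and
\begin{equation*}
U\asymp R^{2-2k-4\theta},\qquad J\asymp R^{2+d-6\theta},\qquad LJ\asymp R^{4-2k+d-6\theta}.
\end{equation*}
The condition $J\le KR^{-\epsilon}$ and the required bounds for the third and fourth terms follow, respectively, from
\begin{align}
2-k+d&<6\theta,\label{eq:c1}\\
114-57k+16d&\le316\theta,\label{eq:c2}\\
12-6k+3d&\le34\theta.\label{eq:c3}
\end{align}
The fifth term requires $4-2k+d\le12\theta$, which is implied by \eqref{eq:c3}. The left-hand sides of \eqref{eq:c1}--\eqref{eq:c3} decrease in $k$ and increase in $d$. The table below shows what these conditions become at three points.
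\begin{equation*}
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccc}
(k,d)&\text{\eqref{eq:c1}}&\text{\eqref{eq:c2}}&\text{\eqref{eq:c3}}\\ \hline
(\frac{6\theta}5,\ \frac23-2\theta)&\theta>\frac{20}{69}&\theta\geq\frac{935}{3123}&\theta\geq\frac{35}{118}\\
(\frac{8\theta}7,\ \frac23-\frac{16\theta}7)&\theta>\frac{28}{99}&\theta\geq\frac{77}{258}&\theta\geq\frac{49}{167}\\
(\theta+\frac19,\ \frac23-2\theta)&\theta>\frac{23}{81}&\theta\geq\frac{71}{243}&\theta\geq\frac{20}{69}
\end{array}
\end{equation*}

Suppose that $\theta=935/3123$. All conditions in the first two rows hold. If $k\geq6\theta/5$, then \eqref{eq:kd} and the first row give \eqref{eq:c1}--\eqref{eq:c3}. If $k<6\theta/5$ and $Q\geq R^{2/3}$, then $S(K,Q)\lesssim E$ by \eqref{eq:Sls} with $r=3$. If $Q<R^{2/3}$, then $d<2/3-2k\le2/3-16\theta/7$ by \eqref{eq:kd}, and the second row applies.

Suppose that $\theta=71/243$ and that \eqref{eq:Z} holds. By \eqref{eq:Sz}, we may assume that $k\geq(d+8\theta)/6$. On the line $k=(d+8\theta)/6$, the three left-hand sides increase with $d$. By \eqref{eq:kd}, they are therefore largest at the point in the third row, where all three conditions hold. This completes the proof. \qed

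\section{Applications}\label{sec:appl}
We now deduce Theorems \ref{thm:main} and \ref{thm:gauss}. Both rest on the following form of Theorem \ref{thm:hurwitz}.

\begin{lem}\label{lem:local}
Let $D\geq1$ and $M=8D$. Let $\omega$ be a bounded function such that $\omega(vm)$, for $v\mid M^\infty$ and $(m,M)=1$, depends only on $v$ and on $m$ modulo $M$. Then, for certain constants $c_1,c_2$,
\begin{equation*}
\sum_{n\le X}\omega(n)\sqrt n\prod_{p\nmid M}\sigma_p(Dn)=c_1X^{3/2}+c_2X+O\bigl(X^{(1+\theta)/2+\epsilon}\bigr).
\end{equation*}
\end{lem}
\begin{proof}
Write $n=vm$ as in the statement, and let $v_0$ be the squarefree part of $v$. For $p\nmid M$ we have $\sigma_p(Dn)=\sigma_p(Dv_0m)$. The product $\prod_{p\mid M}\sigma_p(Dv_0m)$ depends only on $v_0$ and on the class $a$ of $m$ modulo $M$. It is nonzero by \eqref{eq:classnumber}, and there are finitely many pairs $(v_0,a)$. So the summand equals
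\begin{equation*}
\omega_{v,a}\sqrt v\,H(4Dv_0m),\qquad\omega_{v,a}\ll1.
\end{equation*}
Apply \eqref{eq:hurwitz} to the sum over $m\le X/v$, noting that it holds trivially when $X/v<1$. All three resulting series over $v\mid M^\infty$ converge, because $(1+\theta)/2>1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
After scaling, we may assume that $A$ has integer entries. Put $D=\det A$ and $M=8D$. As in \cite{CCU}, we separate the Eisenstein and cuspidal parts of the theta series. By Siegel's theorem \cite{Si} (see also \cite{DS}), the number of representations of $n\geq1$ by $F$ is
\begin{equation}\label{eq:siegel}
r_F(n)=2\pi\sqrt{n/D}\prod_p\delta_p(n)+b(n).
\end{equation}
Here $\sum b(n)e(nz)$ is a cusp form of weight $3/2$ and level $4D$, and
\begin{equation*}
\delta_p(n)=\sum_{k\geq0}A_{p^k}(n),\quad A_c(n)=\frac1{c^3}\sum_{\substack{t\Mod{c}\\(t,c)=1}}\ \sum_{\mathbf x\Mod{c}}e\Bigl(\frac{t(F(\mathbf x)-n)}c\Bigr).
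\end{equation*}

First, consider the product in \eqref{eq:siegel}. For $(c,M)=1$, diagonalizing $F$ modulo $c$ and using \eqref{eq:gauss} gives
\begin{equation*}
\sum_{\mathbf x\Mod{c}}e(tF(\mathbf x)/c)=\Bigl(\frac Dc\Bigr)G(t,c)^3=c\,G(-Dt,c).
\end{equation*}
By \eqref{eq:Bgauss}, $A_c(n)=B_c(Dn)/c$. Thus $\delta_p(n)=\sigma_p(Dn)$ for $p\nmid M$. For $p\mid M$, the density $\delta_p(n)$ is bounded because $A_c(n)\ll c^{-1/2}$. It does not change when $n$ is multiplied by the square of a $p$-adic unit. Hence Lemma \ref{lem:local} applies to the first term of \eqref{eq:siegel}.

Second, we show that
\begin{equation}\label{eq:cusp}
\sum_{n\le X}b(n)\lesssim R^{31/24}.
\end{equation}
Write $b=b_0+b_1$. Here $b_0$ comes from a linear combination of unary theta series $\sum_m\chi(m)m\,e(tm^2z)$ with $\chi$ odd, and $b_1$ comes from a cusp form orthogonal to all such series. Partial summation gives $\sum_{n\le X}b_0(n)\ll R$. We have two bounds for $b_1$:
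\begin{equation*}
b_1(n)\ll n^{1/2+\epsilon},\qquad b_1(n)\ll n^{7/16+\epsilon}v^{5/16},\quad v=(n,M^\infty).
\end{equation*}
The first holds because $r_F(n)$, the first term of \eqref{eq:siegel} and $b_0(n)$ are all $O(n^{1/2+\epsilon})$. The second is \cite[Corollary~2]{BH}.

Let $K=R^{5/12}$. We use the second bound for $v\le K$ and the first for $v>K$. There are $\lesssim1$ possible values of $v\le 2X$, and each $v>K$ divides at most one integer in $(X,X+K]$. Therefore
\begin{equation}\label{eq:short}
\sum_{X<n\le X+K}|b_1(n)|\lesssim KR^{7/8}+R.
\end{equation}

Let $b^*(l)$ be the coefficients of the Fricke transform of $\sum b_1(n)e(nz)$. Hecke's mean square bound gives $\sum_{l\le Y}|b^*(l)|\ll Y^{5/4}$. By \cite{CN}, the functional equation implies the absolutely convergent Bessel expansion
\begin{equation*}
\mathcal B(X):=\sum_{n\le X}b_1(n)(X-n)=C\sum_{l\geq1}b^*(l)\Bigl(\frac Xl\Bigr)^{5/4}J_{5/2}(C'\sqrt{lX})
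\end{equation*}
with constants $C$ and $C'>0$. The $l$-th term is $O(|b^*(l)|Xl^{-3/2})$, and its derivative in $X$ is $O(|b^*(l)|X^{1/2}l^{-1})$. Hence
\begin{equation*}
\frac{\mathcal B(X+K)-\mathcal B(X)}K\ll R\sum_{l\geq1}\frac{|b^*(l)|}{l}\min\Bigl(1,\frac R{K\sqrt l}\Bigr)\ll R^{3/2}K^{-1/2}.
\end{equation*}
The left-hand side differs from $\sum_{n\le X}b_1(n)$ by at most the sum in \eqref{eq:short}. This proves \eqref{eq:cusp}.

Since $\theta>7/24$, we have shown that
\begin{equation*}
\sum_{n\le R^2}r_F(n)=c_1R^3+c_2R^2+O(R^{1+\theta+\epsilon}).
\end{equation*}
Landau's classical bound $\mathcal R_F(R)\ll R^{3/2}$ forces $c_1=4\pi/(3\sqrt D)$ and $c_2=0$. \qed

\subsection{Proof of Theorem \ref{thm:gauss}}
Recall that $H(n)=H(4n)/4$ for $n\equiv3\Mod{8}$ and $H(n)=H(4n)/2$ for $n\equiv7\Mod{8}$. By \eqref{eq:classnumber}, Lemma \ref{lem:local} with $D=1$ applies to both sums on the right-hand side of
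\begin{equation*}
\sum_{n\le X}H(n)=\sum_{n\le X/4}H(4n)+\sum_{\substack{n\le X\\ n\equiv3\Mod{4}}}H(n).
\end{equation*}
By M\"obius inversion,
\begin{equation*}
\sum_{n\le X}h(-n)=\sum_{f\geq1}\mu(f)\sum_{n\le X/f^2}H(n)+O(1),
\end{equation*}
where the term $O(1)$ accounts for the discriminants $-3$ and $-4$. As $\sum_ff^{-1-\theta}$ converges, we obtain an asymptotic formula with a main term $c_1X^{3/2}+c_2X$ and the required error. Comparison with \cite{CI2} identifies the two constants. \qed

\end{document}
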